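\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\ddc}{dd^c}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{defin}{Definition}

\title[Defect Relations in Higher Codimension]
{Defect Relations in Higher Codimension and a Picard Theorem for Entire Mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a defect relation for linear subspaces of any codimension $\ell$ and
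transcendental holomorphic mappings $\C^n\to\PP^m$. The hypothesis is an
$L\log L$ form of the growth condition under which Chern and Wu showed that
almost every target is attained. The conclusion is that the truncated defects
at the base points of a covering family of curves of degree $d$ in the
Grassmannian add up to at most $(\ell+1)d$. In particular, the omitted
subspaces lie on an algebraic hypersurface. We also show that an entire mapping
of $\C^n$ with the largest growth allowed by B\'ezout's inequality takes every
value outside an algebraic hypersurface. The constant is sharp for points, and
the $L\log L$ bound cannot be relaxed by any unbounded factor.
\end{abstract}
\maketitle

\section{Introduction}

Equidistribution theorems in codimension two or more usually leave out a set of
targets that is only known to be small in measure or in capacity. Russakovskii
and Shiffman \cite{RS} proved such a theorem, with a pluripolar exceptional set,
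for sequences of rational mappings whose $\ell$-th intermediate degree dominates
the preceding one. For iterates they asked whether the exceptional set is
algebraic; answers were given by Guedj \cite{Gu} and by Dinh, Nguyen and Truong
\cite{DNT}. The theory of \cite{RS} is modeled on the value distribution of one
transcendental mapping. There the same question is much older, and there is no
invariance to exploit. This is the case that we treat.

In one variable the answer is Nevanlinna's form of Picard's theorem \cite{Ne}:

\medskip
{\it The truncated defects $\theta(w)$ of a transcendental meromorphic function
satisfy $\sum_{w\in\PP^1}\theta(w)\le2$.}
\medskip

There are defect relations for divisors in several variables; see
\cite{CG,GK,St}. For points and other targets of higher codimension the
situation is different. A Fatou--Bieberbach mapping of $\C^2$ omits an open
set, and the number of pre-images of a given point cannot be bounded in terms of
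the growth of the mapping \cite{CS}.

Let $f:\C^n\to\PP^m$ be holomorphic and fix $1\le\ell\le\min(n,m)$. Let $\omega$
be the Fubini--Study form of mass one, $\beta=\ddc|z|^2$ and $B_r=\{|z|<r\}$.
The role of the intermediate degrees is played by
$$t_j(r)=\frac1{r^{2(n-j)}}\int_{B_r}f^*\omega^j\wedge\beta^{n-j},\qquad
T_j(r)=\int_1^r t_j(s)\frac{ds}s\;.$$
We write $\G$ for the Grassmannian of linear subspaces of codimension $\ell$ in
$\PP^m$, in its Pl\"ucker embedding, and put $N=\dim\G$. The basic positive
result goes back to Chern \cite{Ch} and Wu \cite{Wu} (see also \cite{GK,St}):

\medskip
{\it If $\liminf t_{\ell-1}(r)/T_\ell(r)=0$, then $f(\C^n)$ meets almost every
$W\in\G$.}
\medskip

This is a theorem of Casorati--Weierstrass type. Later work, such as
\cite{MSS,BS}, estimates exceptional sets by capacities. We know of no result in
codimension $\ell\ge2$ that gives a defect relation, or that confines the
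exceptional targets of a transcendental mapping to algebraic sets. We prove both
under a slightly stronger growth condition, and we show that the condition of
Chern and Wu alone is not enough.

For $W\in\G$, let $Z_W$ be the union of the $(n-\ell)$-dimensional components of
$f^{-1}(W)$, without multiplicities, and put
$$\bar n(r,W)=\frac1{r^{2(n-\ell)}}\int_{Z_W\cap B_r}\beta^{n-\ell},\qquad
\bar N(r,W)=\int_1^r\bar n(s,W)\frac{ds}s\;.$$
The {\it truncated defect} of $W$ is
$$\theta(W)=1-\limsup_{r\to\infty}\frac{\bar N(r,W)}{T_\ell(r)}\;.$$
It equals $1$ if $f$ omits $W$. To state the growth condition, let
$d\mu=\beta^n/|z|^{2n}$ and
$$x_j=|z|^{2j}\,\frac{f^*\omega^j\wedge\beta^{n-j}}{\beta^n}\;,\qquad x_{-1}=0,
\qquad\lambda=\log(3+x_{\ell-1})\;.$$
Thus $x_j$ is a constant multiple of $|z|^{2j}\|\bigwedge^jdf\|^2$. With all
integrals taken over $1<|z|<r$, we set
$$A(r)=\int(1+x_{\ell-1})\,d\mu,\quad S(r)=\int(1+x_{\ell-1})\lambda\,d\mu,\quad
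S'(r)=\int x_{\ell-2}\,\lambda\,d\mu\;.$$
Integration by parts gives
\begin{equation}\label{xj}
\int_{1<|z|<r}x_j\,d\mu=t_j(r)-t_j(1)+2(n-j)T_j(r)\;.
\end{equation}
So $A$ is essentially the quantity of Chern and Wu, and $S\ge A$ is its
$L\log L$ counterpart. If $\ell\le2$, then $S'=O(A)$.

\begin{defin}
We say that $f$ is {\it $\ell$-regular of type $\kappa$}, where
$0\le\kappa<\infty$, if there are $r_k\to\infty$ and $0<h_k\le1$ such that, with
$R_k=e^{h_k}r_k$, one of the following holds:
\begin{enumerate}
\item[(a)] $\kappa=0$ and $S(R_k)=o\big(h_k^3\,T_\ell(r_k)\big)$;
\item[(b)] $S(R_k)\le\kappa h_k^3\,T_\ell(r_k)$ and
$A(R_k)+S'(R_k)=o\big(h_k^3\,T_\ell(r_k)\big)$.
\end{enumerate}
\end{defin}

If $T_\ell$ has finite order, then $\liminf T_\ell(er)/T_\ell(r)<\infty$, so (a)
holds with $h_k=1$ as soon as $S=o(T_\ell)$. For arbitrary growth it suffices
that $S=O(T_\ell/\log^7T_\ell)$, by Borel's growth lemma with
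$h_k=\log^{-2}T_\ell(r_k)$. For $\ell=1$ we have $S=O(\log r)$, and every
transcendental mapping satisfies (a).

A {\it moving curve through} $W_1,\dots,W_q\in\G$ consists of a proper
holomorphic submersion $\cX\to U$ onto a connected manifold, with connected
one-dimensional fibres, together with $q$ disjoint holomorphic sections and a
holomorphic map $\cX\to\G$. We require that this map have rank $N$ somewhere and
send the $i$-th section to the point $W_i$. The {\it degree} of the moving curve
is the degree of the pull-back of $\cO_\G(1)$ to a fibre. Our main result is as
follows.

\begin{theorem}\label{main}
Let $f:\C^n\to\PP^m$ be holomorphic and $\ell$-regular of type $\kappa$. If there
is a moving curve of degree $d$ through $W_1,\dots,W_q$, then
$$\sum_{i=1}^q\theta(W_i)\le(\ell+1+C\kappa)\,d\;,$$
where $C$ depends only on $n$ and $m$.
\end{theorem}

For $n=m=1$ and the curve $\PP^1$ itself, this is Nevanlinna's relation. In
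general it gives the following description of the exceptional set.

\begin{cor}\label{alg}
Let $f$ be as in Theorem~\ref{main} and put $\Lambda=\ell+1+C\kappa$.
\begin{itemize}
\item[\rm i)] If $N$ hypersurfaces of degree $p$ in $\G$ meet transversally at the
distinct points $W_1,\dots,W_q$, then $\sum\theta(W_i)\le\Lambda\,p^{N-1}\deg\G$.
\item[\rm ii)] For $0<\epsilon\le1$, the set $\cE_\epsilon=\{\theta\ge\epsilon\}$
lies on an algebraic hypersurface of degree at most $C\Lambda/\epsilon$. For
$\ell=m$ the degree is at most $m!\,\Lambda/\epsilon$.
\end{itemize}
In particular, the omitted subspaces lie on one algebraic hypersurface, and
$\limsup\bar N(r,W)/T_\ell(r)\ge1$ for all $W$ outside countably many.
\end{cor}

For entire mappings $F:\C^n\to\C^m\subset\PP^m$ there is a sufficient condition
in classical terms. Let $\|F\|_r=\max_{|z|\le r}|F|$. One always has
$T_\ell(r)=O\big((\log\|F\|_{2r})^\ell\big)$. This is B\'ezout's inequality on
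average (cf.\ \cite{Ca}), the analogue of the bound
$\delta_\ell\le\delta_1^\ell$ for the intermediate degrees in \cite{RS}. When
this order of growth is attained, Picard's theorem holds:

\begin{theorem}\label{picard}
Let $F:\C^n\to\C^m$ be a transcendental entire mapping with
$$\limsup_{r\to\infty}\frac{T_\ell(r)}{(\log\|F\|_{2r})^\ell}>0\;.$$
Then $F$ is $\ell$-regular of some type, so Corollary~\ref{alg} applies. In
particular, if $\ell=m=n$, there is a polynomial $P\not\equiv0$ such that the
equation $F(z)=w$ has a solution whenever $P(w)\ne0$.
\end{theorem}

\begin{rem}
The proof has three steps. We first bound the total curvature of the pre-image
of a generic curve of targets, which allows us to apply Ahlfors' theory of
covering surfaces. Next we deduce that most inverse branches of $f$ exist on most
small balls. Both steps concern generic targets only. We reach the given targets
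$W_i$ by Hartogs extension.

Counting islands on curves of controlled topology is familiar from the theory of
laminar currents \cite{BLS}. Constructing inverse branches on lines, and
extending them to balls by the theorem of Sibony and Wong, is a method from
complex dynamics \cite{BD,DS,DNT}. Length--area arguments in higher dimension
appear in \cite{dT2,BS}.
\end{rem}

\section{Examples and open questions}

The upper bounds in the two examples come from (\ref{xj}) and
Lemma~\ref{bezout}.

\medskip\noindent{\it Example 1.\/} Let $F=(e^{z_1},\dots,e^{z_n})$ and $\ell=n$.
The nonempty fibres are translates of a lattice of rank $n$, so $T_n(r)\ge cr^n$.
As a map to $\PP^n$, $F$ has bounded derivative, so $S(r)=O(r^{n-1}\log^2r)$. Thus
$F$ is $n$-regular of type $0$. It omits the hyperplanes $w_0\cdots w_n=0$.

Take general forms $P_1,\dots,P_{n-1}$ of degree $n+1$. For small
$u\in\C^{n-1}$, the equations $P_j+u_jw_0\cdots w_n=0$ define a moving curve of
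degree $d=(n+1)^{n-1}$ through $(n+1)d$ fixed points of these hyperplanes. Hence
equality can hold in Theorem~\ref{main}, in every dimension.

\medskip\noindent{\it Example 2.\/} Let $Q$ be an entire function, $\ell=2$, and
$$F(z_1,z_2)=\big(e^{z_1},\;e^{z_2}+Q(e^{z_1})\big)\;.$$
This mapping omits the graph of $Q$, the line $w_1=0$ and the line at infinity.
Its fibres are again translates of a lattice, so $T_2(r)\ge cr^2$. If
$\log\|F\|_r\le r\psi(r)$ for large $r$, with $\psi$ increasing, then
$$A(er)+S'(er)=O\big(r\psi(6r)\big),\qquad S(er)=O\big(r^2\psi(6r)^2\big)\;.$$

Suppose that $Q$ is a polynomial of degree at least $2$. Then $\psi$ can be taken
constant, and (b) holds. The omitted curve has degree $d=\deg Q+2>3$. Together
with a general curve of degree $d$ it spans a pencil with $d^2>3d$ base points,
all omitted. So the term $C\kappa$ cannot be dropped, and $o$ cannot be replaced
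by $O$ in (a).

On the other hand, for any $\psi$ tending to infinity, however slowly, we can take
$Q$ transcendental. Then the omitted set is Zariski dense. Yet $F$ satisfies the
condition of Chern and Wu and the second condition in (b), and $S(er)/T_2(r)$
grows as slowly as we like. So the bound on $S$ in (b) is the exact threshold for
an algebraic exceptional set.

\medskip We leave two questions open. The term $S'$ is used only in
Lemma~\ref{constant}, and it is a restriction only when $\ell\ge3$ and $\kappa>0$.

{\it Can $S'$ be removed from condition {\rm(b)}?}

The relation in Theorem~\ref{main} is the one that Lelong numbers satisfy.

{\it If $\kappa=0$, is there a closed positive $(1,1)$-current in the class
$(\ell+1)c_1(\cO_\G(1))$ whose Lelong number at each $W$ is at least
$\theta(W)$?}

\section{Notation and terminology}

We normalize $d^c$ so that $\ddc\log|z|^2$ is the unit mass at $0\in\C$. Until
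Section~\ref{s-entire}, $f$ is $\ell$-regular of type $\kappa$. In particular
$T_\ell\not\equiv0$, so $f$ has rank at least $\ell$. Limits are taken as
$k\to\infty$, and we often drop the index $k$. The letter $C$ denotes constants
depending only on $n$ and $m$. Constants $c$ may depend on other fixed data, but
never on $k$.

Let $L$ run over the $\ell$-dimensional linear subspaces of $\C^n$, and let $dL$
and $dW$ be the invariant probability measures. For almost all $L$, the map
$f|_L$ has rank $\ell$. For functions $u\ge0$ and $0\le j\le\ell$, polar
coordinates give
\begin{equation}\label{slice}
\int dL\int_Lu\,f^*\omega^j\wedge\big(\beta/|z|^2\big)^{\ell-j}\le
C\int u\,x_j\,d\mu\;.
\end{equation}
By Crofton's formula, the mean over $L$ of $\int_{L\cap B_r}f^*\omega^\ell$ is
$t_\ell(r)$. An isolated point of $L\cap f^{-1}(W)$ lies on $Z_W$, so by the same
formula the mean number of such points in $B_r$ is at most $\bar n(r,W)$.

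We shall also average over the radius. Choose a smooth function $0\le a\le1$ with
support in $[1,\log r_k+h/2]$, equal to $1$ on $[2,\log r_k]$, decreasing after
that, and with $|a'|\le C/h$. For a quantity $u$ depending on the ball
$B=L\cap B_{e^s}$, put
$$\langle u\rangle=\frac1\tau\int dL\int u\;a(s)\,ds\;,\qquad\text{where}\quad
\tau=\int t_\ell(e^s)a(s)\,ds\;.$$
Since the average of the currents $[W]$ is $\omega^\ell$,
\begin{equation}\label{mean}
\int_\G\big\langle\#\big(B\cap f^{-1}(W)\big)\big\rangle\,dW=1\;.
\end{equation}
Up to a bounded term, $\tau$ is the average of $T_\ell(e^s)$ for the probability
measure $-a'(s)ds$ on $[\log r_k,\log R_k]$. In particular
$\tau\ge T_\ell(r_k)-O(1)$. The same computation applies to $\bar n$ and
$\bar N$. Hence, if $\nu(W)$ is the number of isolated points of
$B\cap f^{-1}(W)$, then for every $W$,
\begin{equation}\label{defect}
\limsup_{k\to\infty}\langle\nu(W)\rangle\le1-\theta(W)\;.
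\end{equation}

Averaging over $s$ amounts to integrating against the weight
$$\chi(z)=\int_{\log|z|}^\infty a(s)\,ds\;.$$
Its derivatives are supported in the shell $\cA=\{1<|z|<R_k\}$. A nonnegative
function $v$ on the line satisfies $v'^2\le2v\sup|v''|$. Therefore
\begin{equation}\label{chi}
a(\log|z|)^2\le\frac Ch\,\chi\;,\qquad
\pm\ddc\chi\le\frac Ch\,\frac\beta{|z|^2}\;.
\end{equation}
We also fix a smooth function $0\le\chi_1\le|z|^{-2}$ with support in $\cA$, equal
to $|z|^{-2}$ on the support of $d\chi$, such that
$\pm\ddc\chi_1\le Ch^{-2}|z|^{-4}\beta$.

We use two classical theorems. The first is due to Sibony and Wong \cite{SW}; see
also \cite[\S3]{DNT}.

\begin{lemma}\label{sw}
For each $\delta>0$ there is $c=c(\delta,N)>0$ with the following property. Suppose
that a holomorphic germ at $0\in\C^N$ extends holomorphically, with modulus at
most $1$, to the disc of radius $\rho$ on each line through $0$ in a set of measure
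at least $\delta$. Then it extends, with modulus at most $1$, to the ball of radius
$c\rho$.
\end{lemma}

For a compact connected surface $\Sigma$ with nonempty boundary, put
$\varrho(\Sigma)=\max(0,b_1(\Sigma)-1)$. Let $X_0$ be a compact connected bordered
Riemann surface with a conformal metric. Ahlfors' covering theorem \cite{Ah,dT1}
states that every nonconstant holomorphic map $\Sigma\to X_0$ satisfies
$$\varrho(\Sigma)\ge\big(b_1(X_0)-1\big)
\frac{\operatorname{area}(\Sigma)}{\operatorname{area}(X_0)}-c\,l\;.$$
Here $l$ is the length of the part of $\partial\Sigma$ lying over the interior of
$X_0$, area and length are pulled back from $X_0$, and $c$ depends only on $X_0$
and its metric. We need the following consequence.

\begin{lemma}\label{ahlfors}
Let $X$ be a compact Riemann surface of genus $\gamma$, with an area form $\eta$ of
mass one, and let $D_1,\dots,D_q$, $q\ge1$, be disjoint closed coordinate discs.
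Let $\zeta:\Sigma\to X$ be holomorphic and unramified over the circles
$\partial D_i$, with $\partial\Sigma$ transverse to their pre-images. Let $I$ be the
number of components of $\zeta^{-1}(\bigcup D_i)$ that do not meet
$\partial\Sigma$. Then
$$(q+2\gamma-2)\int_\Sigma\zeta^*\eta\le
I+\varrho(\Sigma)+c\operatorname{length}(\zeta|_{\partial\Sigma})\;,$$
with $c$ independent of $\Sigma$ and $\zeta$.
\end{lemma}

\begin{proof}
We may assume that $\zeta$ is nonconstant. Let $X_0$ be the closure of
$X\setminus\bigcup D_i$ and let $\Sigma'=\zeta^{-1}(X_0)$. A component of
$\zeta^{-1}(D_i)$ containing an arc of $\partial\Sigma$ carries no $2$-cycle
relative to $\Sigma'$. So $H_2(\Sigma,\Sigma')$ has rank $I$, and
$b_1(\Sigma')\le b_1(\Sigma)+I$. Thus the sum of $\varrho$ over the components of
$\Sigma'$ is at most $\varrho(\Sigma)+I$. Apply Ahlfors' theorem to each of these
components, noting that $b_1(X_0)-1=q+2\gamma-2$. By Stokes' theorem,
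$\operatorname{area}(\Sigma')/\operatorname{area}(X_0)$ differs from
$\int_\Sigma\zeta^*\eta$ by at most a constant times the length of the boundary.
\end{proof}

\section{The total curvature of the pre-image of a curve}

Fix a nonconstant holomorphic map $\phi:X\to\G$ of degree $d$, with $X$, $\gamma$
and $\eta$ as in Lemma~\ref{ahlfors}. We move $\phi$ by linear maps. Let
$\PP^M=\PP(\operatorname{End}\C^{m+1})$, with the Fubini--Study form $\Omega$ of the
Hilbert--Schmidt norm and the probability measure $dg=\Omega^M$. For fixed $W$,
the subspace $g^{-1}W$ is distributed according to $dW$. Regarding $\phi(\zeta)$ as
a subspace of $\C^{m+1}$, put
\begin{align*}
\cY&=\{(w,g,\zeta)\in\PP^m\times\PP^M\times X:\ gw\in\phi(\zeta)\}\;,\\
Y=Y_L&=\{(z,g,\zeta)\in L\times\PP^M\times X:\ gf(z)\in\phi(\zeta)\}\;.
\end{align*}
We omit pull-backs by projections from the notation. The map $Y\to L\times X$ is a
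bundle with fibre $\PP^{M-\ell}$, so $Y$ is a manifold of dimension $M+1$. Its
fibre over $g$ is denoted by $\Sigma_g\subset L\times X$.

Let $Q$ be the universal quotient bundle on $\G$, of rank $\ell$. Then $Y$ is the
zero set of the section $\Phi=gf(z)\bmod\phi(\zeta)$ of
$$E=f^*\cO(1)\otimes\cO_{\PP^M}(1)\otimes\phi^*Q\;.$$
By Sard's theorem, for almost all $g$ the $\ell\times(\ell+1)$ matrix
$(\partial_z\Phi,\partial_\zeta\Phi)$ has rank $\ell$ along $\Sigma_g$, which is
then a smooth curve. For almost all $g$, moreover, $z$ is nonconstant on each
component of $\Sigma_g$. Otherwise $f(L)$ would meet
$g^{-1}\bigcap_\zeta\phi(\zeta)$, which has codimension greater than $\ell$.

Let $J=(J_1,\dots,J_\ell)$ be the $\ell\times\ell$ minors that contain the column
$\partial_\zeta\Phi$, in orthonormal coordinates on $L$. They are holomorphic
sections of $\cL=\det E\otimes K_X$ on $Y$. With the standard metrics, and the
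metric $\eta$ on $X$,
$$c_1(\cL)=\ell f^*\omega+\ell\,\Omega+\eta_0\;,\qquad
\int_X\eta_0=d+2\gamma-2\;,$$
where $\eta_0$ is a smooth form on $X$.

Let $w$ be a local coordinate on $\Sigma_g$. The positive measure
$K=\ddc\log|dz/dw|^2$ is $-1/2\pi$ times the Gauss curvature of the curve
$z:\Sigma_g\to L$, with point masses at its branch points. By Cramer's rule, the
$J_i$ are, up to sign, the $z$-components of a nowhere vanishing tangent vector to
$\Sigma_g$. Since $\log|z|^2$ is subharmonic on $\Sigma_g$, we obtain
\begin{equation}\label{K}
K=\ddc\log|J|^2+c_1(\cL)\le\ddc\log y+\ell f^*\omega+\eta_0\;,
\end{equation}
where $y=|z|^{2\ell-2}|J|^2$.

For a $(1,1)$-form or measure $\Theta$ and a function $u$, we define two functions
of $g$:
$$[\Theta]=\frac1\tau\int dL\int_{\Sigma_g}\chi\,\Theta\;,\qquad
\{u\}=\frac1{h\tau}\int dL\int_{\Sigma_g\cap\{z\in\cA\}}u\,\frac\beta{|z|^2}\;.$$
In a relation between functions of $g$, the symbol $o(1)$ stands for a function
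that tends to zero in $L^1(\PP^M)$. Our key estimate is the following.

\begin{proposition}\label{curv}
$[K]\le(\ell+1+C\kappa)\,d+2\gamma-2+o(1)$.
\end{proposition}

We begin with the error terms.

\begin{lemma}\label{errors}
We have $\{1\}=o(1)$, $\{\log(1+1/y)\}=o(1)$, and
$$\limsup\int\{\log(1+y)\}\,dg\le C\kappa d\;.$$
\end{lemma}

\begin{proof}
At a point of $Y$, choose orthonormal coordinates $(g',g'')$ on the tangent space
of $\PP^M$, with $g''$ along the fibre $\PP^{M-\ell}$. Then $\partial_{g''}\Phi=0$,
and $\partial_{g'}\Phi$ is a fixed multiple of an isometry. Solving $d\Phi=0$ for
$dg'$ shows that, on $Y$, the form $dz_i\wedge dg'\wedge dg''$ equals
$J_i\,dz\wedge d\zeta\wedge dg''$ times a factor of fixed modulus. Hence
$$\frac\beta{|z|^2}\wedge\Omega^M=
C\,y\,\frac{\beta^\ell}{|z|^{2\ell}}\wedge\eta\wedge\Omega^{M-\ell}
\qquad\text{on }Y\;.$$

Write $\phi^*c_1(\cO_\G(1))=\psi\eta$, so that $\int\psi\eta=d$. The map
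$\partial_z\Phi$ is $df|_L$ followed by a linear map of norm at most $C$, and
$|\partial_\zeta\Phi|^2\le C\psi$. Thus
\begin{equation}\label{y}
y\le C\psi\,x_{\ell-1}\;,\qquad\log(1+y)\le\lambda+c\;.
\end{equation}
Also $y\log(1+1/y)\le1$. By (\ref{slice}) with $j=0$, the integrals of $\{1\}$ and
$\{\log(1+1/y)\}$ are at most $cA(R_k)/h\tau$. That of $\{\log(1+y)\}$ is at most
$\big(Cd\,S(R_k)+cA(R_k)\big)/h\tau$. The lemma follows from (a) or (b).
\end{proof}

An average over all $g$ is not enough, because we shall need $g$ close to the
identity. The next lemma shows that the terms of (\ref{K}) hardly depend on $g$.

\begin{lemma}\label{constant}
Let $\eta'$ be a smooth real $(1,1)$-form on $X$. Then
$$[f^*\omega]=d+o(1),\qquad[\eta']=\int_X\eta'+o(1),$$
and $[\ddc\log(1+y)]\le C\kappa d+o(1)$.
\end{lemma}

\begin{proof}
Let $\Theta\ge0$ be a smooth closed $(1,1)$-form on $Y$, and let $\alpha$ be a
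$1$-form on $\PP^M$ with $|\alpha|\le1$. By Stokes' theorem,
$$\int_{\PP^M}[\Theta]\,d(\alpha\wedge\Omega^{M-1})=
-\frac1\tau\int dL\int_Yd\chi\wedge\alpha\wedge\Theta\wedge\Omega^{M-1}\;.$$
Apply the Cauchy--Schwarz inequality for the positive form
$\Theta\wedge\Omega^{M-1}$ to $\chi^{-1/2}d\chi$ and $\chi^{1/2}\alpha$, and use
(\ref{chi}). This bounds the mass of $d[\Theta]$. Poincar\'e's inequality on $\PP^M$
then gives
\begin{equation}\label{poincare}
\big\|[\Theta]-\overline\Theta\big\|_{L^1}^2\le
C\,\overline\Theta\cdot\frac1{h\tau}\int dL\int_Y
\chi_1\,\beta\wedge\Theta\wedge\Omega^{M-1}\;,
\end{equation}
where $\overline\Theta=\int[\Theta]\,dg$.

The bundle $\cY\to\PP^m$ has compact fibres of dimension $M+1-\ell$, and $Y$ is its
pull-back by $f|_L$. The unitary group acts on it by
$(w,g,\zeta)\mapsto(uw,gu^{-1},\zeta)$. Therefore the fibre integral of a product of
the forms $\omega$, $\Omega$, $\eta'$ is an invariant form on $\PP^m$, that is, a
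constant multiple of a power of $\omega$.

The fibre integral of $\eta'\wedge\Omega^M$ is $(\int\eta')\,\omega^\ell$. That of
$\Omega^M$ is $d\cdot\omega^{\ell-1}$, because $d$ of the subspaces $\phi(\zeta)$
meet a general $\PP^{\ell-1}$. So the means of $[\eta']$ and $[f^*\omega]$ are
$\int\eta'$ and $d$. If $\Theta$ is $f^*\omega$, $\Omega$ or $\eta'$, the fibre
integral of $\Theta\wedge\Omega^{M-1}$ is a multiple of $f^*\omega^{\ell-1}$. By
(\ref{slice}), the last factor in (\ref{poincare}) is then at most
$cA(R_k)/h\tau$, which tends to zero. This proves the first two assertions, since
$\eta'$ is a difference of positive forms.

By Stokes' theorem and (\ref{chi}),
\begin{equation}\label{third}
\big|[\ddc\log(1+y)]\big|\le C\{\log(1+y)\}\;.
\end{equation}
In case (a), the third assertion now follows from Lemma~\ref{errors}. In case (b),
choose $c>0$ with $c\eta\ge\eta_0$ and put
$$\Theta_0=\ell f^*\omega+\ell\,\Omega+c\eta\;,\qquad
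\Theta=\Theta_0+\ddc\log(1+y)\;.$$
Both $0$ and $\log y$ are $\Theta_0$-plurisubharmonic, so $\Theta\ge0$. By
(\ref{third}) and Lemma~\ref{errors}, $\overline\Theta$ is bounded. Integrating by
parts and using (\ref{y}), we get
\begin{align*}
\int_Y\chi_1\,\beta\wedge\ddc\log(1+y)\wedge\Omega^{M-1}
&=\int_Y\log(1+y)\,\ddc\chi_1\wedge\beta\wedge\Omega^{M-1}\\
&\le\frac c{h^2}\int_{L\cap\cA}\lambda\,f^*\omega^{\ell-2}\wedge
\frac{\beta^2}{|z|^4}\;,
\end{align*}
where the last integral is zero if $\ell=1$. So the last factor in
(\ref{poincare}) is at most $c\big(A(R_k)+S'(R_k)\big)/h^3\tau$, which tends to
zero. Thus $[\Theta]$, and with it $[\ddc\log(1+y)]$, differs from its mean by
$o(1)$. The mean is bounded by (\ref{third}) and Lemma~\ref{errors}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{curv}]
Write $\log y=\log(1+y)-\log(1+1/y)$ in (\ref{K}). By Stokes' theorem and
(\ref{chi}),
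$$[K]\le\ell[f^*\omega]+[\eta_0]+[\ddc\log(1+y)]+C\{\log(1+1/y)\}\;.$$
Now apply Lemmas \ref{errors} and~\ref{constant}.
\end{proof}

\section{Islands and inverse branches}

We put $\Lambda=\ell+1+C\kappa$, with $C$ from Proposition~\ref{curv}. Recall that
$B=L\cap B_{e^s}$. An {\it island} of $\Sigma_g$ over a closed coordinate disc
$D\subset X$ is a compact connected component of $\Sigma_g\cap(L\times D)$ that lies
in $B\times D$. An {\it inverse branch} on an open set of $\G$ is a holomorphic map
$\sigma$ from that set to $B$ such that $f(\sigma(W))\in W$ for all $W$.

Let $b(W,\rho)$ be the number of points of $B\cap f^{-1}(W)$ that are not of the
form $\sigma(W)$ for an inverse branch $\sigma$ on the ball of centre $W$ and radius
$\rho$ in $\G$. In this section we prove the following two propositions.

\begin{proposition}\label{islands}
Let $D_1,\dots,D_q\subset X$ be disjoint closed coordinate discs, and let $I_i$ be
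the number of islands of $\Sigma_g$ over $D_i$. Then
$$\sum_{i=1}^q\langle I_i\rangle\ge q-\Lambda d-o(1)\;.$$
\end{proposition}

\begin{proposition}\label{branches}
There is a constant $c$ such that for all small $\rho>0$,
$$\limsup_{k\to\infty}\int_\G\langle b(W,\rho)\rangle\,dW\le c\rho^2\;.$$
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{islands}]
We first check general position. Suppose that $f|_L$ has rank $\ell$. For each fixed
$\zeta$, the equation $\det\partial_z\Phi=0$ defines a subset of $Y$ of dimension at
most $M-1$. As $\zeta$ runs over the circles $\partial D_i$, these subsets form a
real analytic set of dimension less than $2M$, whose image in $\PP^M$ has measure
zero. So for almost all $g$, the map $\zeta:\Sigma_g\to X$ is unramified over the
circles. Almost every $s$ is a regular value of $\log|z|$, both on $\Sigma_g$ and on
the pre-images of the circles. For such $(L,g,s)$, Lemma~\ref{ahlfors} applies to
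each component $\Sigma$ of $\Sigma_g\cap(\overline B\times X)$.

Give $\Sigma_g$ the metric induced from $L$, and let $k_0$ be the geodesic curvature
of the level curves of $|z|$. The Gauss--Bonnet formula and the positivity of $K$
give
$$\varrho(\Sigma)\le K(\Sigma)+\frac1{2\pi}\int_{\partial\Sigma}|k_0|\;.$$
We sum over the components and average. Writing $\partial$ for the union of their
boundaries, we obtain
\begin{equation}\label{sum}
(q+2\gamma-2)[\eta]\le\sum_i\langle I_i\rangle+[K]+
c\Big\langle\int_\partial\big(|k_0|+|d\zeta|\big)\Big\rangle\;.
\end{equation}

Let $\mathrm{II}$ be the second fundamental form of $\Sigma_g$ in $L$.
Differentiating $|z|^2$ twice along a level curve gives
$$|k_0|\,\big|\nabla\log|z|\big|\le\frac1{|z|^2}+\frac{|\mathrm{II}|}{|z|}\;.$$
The Gauss equation for a complex curve gives $|\mathrm{II}|^2\beta\le CK$. We also
have $|d\zeta|^2\beta\le C\eta$ and $|\nabla\log|z||\le1/|z|$. By the coarea formula,
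the last average in (\ref{sum}) is at most
$$\frac C\tau\int dL\int_{\Sigma_g}a(\log|z|)
\Big(\frac1{|z|^2}+\frac{|\mathrm{II}|+|d\zeta|}{|z|}\Big)\beta\;.$$
By the Cauchy--Schwarz inequality and (\ref{chi}), this is at most
$$C\{1\}+C\{1\}^{1/2}\big([K]+[\eta]\big)^{1/2}\;.$$
It is $o(1)$, since $\{1\}=o(1)$ while $[K]$ and $[\eta]$ are bounded in $L^1$. We
insert $[\eta]=1+o(1)$ and Proposition~\ref{curv} in (\ref{sum}). The terms
$2\gamma-2$ cancel, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{branches}]
The constants $c$ in this proof do not depend on $\rho$. Take a standard chart
$\C^N=\operatorname{Hom}(\C^{m+1-\ell},\C^\ell)$ of $\G$, with origin $W_0$. The
translations of the chart come from $GL(m+1,\C)$. So does the linear action of
$GL(m+1-\ell,\C)\times GL(\ell,\C)$, under which a matrix $\xi_0$ of maximal rank has
an open orbit.

For almost all $(L,g)$, the map $f|_L$ is transverse to $g^{-1}W_0$. Each point
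$z\in B\cap f^{-1}(g^{-1}W_0)$ then determines a germ $\sigma_z$ at $0\in\C^N$ with
$\sigma_z(0)=z$ and $f(\sigma_z(w))\in g^{-1}w$. Call $z$ {\it $\xi$-good} if
$\zeta\mapsto\sigma_z(\zeta\xi)$ extends to a holomorphic map from $\{|\zeta|<\rho\}$
to $B$. Let $v(g,\xi)$ be the number of points $z$ that are not $\xi$-good.

We apply Proposition~\ref{islands} to the curve $\phi:\PP^1\to\G$ given by
$\phi(\zeta)=\zeta\xi_0$, and to $q\ge1/(c\rho^2)$ disjoint discs of radius $\rho$
with centres $\zeta_i$ in the unit disc. Let $P_i$ be the translation by
$\zeta_i\xi_0$, and let $n_i$ be the number of points of
$B\cap f^{-1}(g^{-1}\phi(\zeta_i))$. For almost all $(L,g)$ these points are simple,
so an island of degree at least two contains at least two of them. Hence at least
$2I_i-n_i$ islands have degree one. Each of these gives a $\xi_0$-good point for
$P_i^{-1}g$. Thus
$$v(P_i^{-1}g,\xi_0)\le2(n_i-I_i)\;.$$
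By (\ref{mean}), $\int\langle n_i\rangle dg=1$. Proposition~\ref{islands} therefore
yields
$$\limsup\sum_{i=1}^q\int\langle v(P_i^{-1}g,\xi_0)\rangle\,dg\le2\Lambda\deg\phi\;.$$
The $P_i$ lie in a fixed compact subset of $GL(m+1,\C)$, so they distort $dg$ by a
bounded factor. It follows that
$\limsup\int\langle v(g,\xi_0)\rangle dg\le c\rho^2$.

Every $\xi$ in a small ball $\Xi$ about $\xi_0$ has the form $P\xi_0$, where $P$ acts
linearly on the chart and stays in a compact set. Since
$v(g,P\xi_0)=v(P^{-1}g,\xi_0)$, we obtain
$$\limsup\int_\Xi d\xi\int\langle v(g,\xi)\rangle\,dg\le c\rho^2\;.$$
Let $v(g)$ be the number of points $z$ that are $\xi$-good for less than half of the
$\xi\in\Xi$. Then $\limsup\int\langle v(g)\rangle dg\le c\rho^2$. For each remaining
point $z$, apply Lemma~\ref{sw} to the linear forms in $\sigma_z$. It shows that
$\sigma_z$ extends to the ball $|w|<\rho/c$ with values in $\overline B$, and hence
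in $B$ by the maximum principle. The relation $f(\sigma_z(w))\in g^{-1}w$ persists by
analytic continuation.

Finally, restrict $g$ to a compact set of invertible elements that has nonempty
interior and is invariant under right multiplication by unitary matrices. On this
set $g^{-1}W_0$ is still uniformly distributed, and $b(g^{-1}W_0,\rho/c)\le v(g)$ for
a larger $c$. Rescaling $\rho$ completes the proof.
\end{proof}

\section{The defect relation and the exceptional set}

In this section we prove Theorem~\ref{main} and Corollary~\ref{alg}. The following
lemma turns islands of a generic curve into pre-images of a given target.

Let $\phi:X\to\G$ be as before, let $\{|\zeta|<2\}$ be a coordinate disc in $X$, and
put $D=\{|\zeta|\le1\}$. For a large integer $p$, let $\Delta_j$ be the open disc of
radius $7/p$ about $\zeta_j=e^{2\pi ij/p}$, for $1\le j\le p$. These discs cover
$\partial D$.

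\begin{lemma}\label{hartogs}
Let $V\subset\PP^M$ be a connected open set of invertible elements containing the
identity, and let $g\in V$. Suppose that $g'^{-1}\phi(\zeta)$ is at distance less than
$\rho$ from $g^{-1}\phi(\zeta_j)$ whenever $g'\in V$ and $\zeta\in\Delta_j$. If
$\Sigma_g$ has $I$ islands over $D$, then
$$I\le\nu(\phi(0))+\sum_{j=1}^pb\big(g^{-1}\phi(\zeta_j),\rho\big)\;.$$
\end{lemma}

\begin{proof}
Let $H$ be an island. Choose an open neighbourhood $O$ of $H$, relatively compact in
$B\times X$, whose closure meets $\Sigma_g\cap(L\times D)$ only in $H$. By
compactness, there are a connected neighbourhood $V_0\subset V$ of $g$ and an open
disc $D'\supset D$ such that $\Sigma_{g'}$ avoids $\partial O$ over $D'$ for all
$g'\in V_0$. Let $Z_0$ be the part of $Y$ over $V_0\times D'$ where $(z,\zeta)\in O$.
It is open and closed in $Y|_{V_0\times D'}$, and it is proper over $V_0\times D'$.
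Its fibres are compact analytic subsets of $L$, hence finite. So $Z_0$ is a branched
covering of $V_0\times D'$, of some degree $\delta\ge1$.

Call $H$ {\it good} if, for every $j$, each of its points over $\zeta_j$ lies on an
inverse branch on the ball of radius $\rho$ about $g^{-1}\phi(\zeta_j)$. Islands are
disjoint, so at most $\sum_jb(g^{-1}\phi(\zeta_j),\rho)$ of them are not good. We
show that good islands give distinct isolated points of $B\cap f^{-1}(\phi(0))$.

Let $H$ be good. For each of its inverse branches $\sigma$ at $\zeta_j$, the graph of
$(g',\zeta)\mapsto\sigma(g'^{-1}\phi(\zeta))$ is a closed submanifold of
$Y|_{V\times\Delta_j}$ of full dimension, hence a connected component. In particular
$Z_0$ is unramified over $(g,\zeta_j)$, and there are exactly $\delta$ such graphs.
Let $Z_j$ be their union. By connectedness and a count of degrees, $Z_j=Z_0$ over
$V_0\times(\Delta_j\cap D')$. If $\Delta_j\cap\Delta_{j'}$ is nonempty, it meets $D'$.
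So $Z_j$ and $Z_{j'}$ agree over one point of $V\times(\Delta_j\cap\Delta_{j'})$, and
therefore over all of it.

The fibres of $Z_0,Z_1,\dots,Z_p$ thus define a holomorphic map
$$\Psi:(V_0\times D')\cup\Big(V\times\bigcup_j\Delta_j\Big)\longrightarrow
\Sym^\delta B\;.$$
Embed the affine variety $\Sym^\delta L$ in a vector space, and expand $\Psi$ in a
Laurent series in $\zeta$ near $\partial D$. The coefficients of the negative powers
are holomorphic on $V$ and vanish on $V_0$, so they vanish identically. Hence $\Psi$
extends holomorphically to $V\times D$, with values in $\Sym^\delta L$. By the maximum
principle for the plurisubharmonic function $\max|z|$ on $\Sym^\delta L$, its values
lie in $\Sym^\delta B$.

Let $D^\circ$ be the interior of $D$ and put
$$Z=\{(z,g',\zeta)\in B\times V\times D^\circ:\ z\in\Psi(g',\zeta)\}\;.$$
This is a branched covering of $V\times D^\circ$, so each of its irreducible
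components has dimension $M+1$ and maps onto $V\times D^\circ$. Over $V_0$ it is
contained in $Y$, and therefore $Z\subset Y$. As $Y$ is a manifold of dimension
$M+1$, the set $Z$ is a union of connected components of $Y|_{V\times D^\circ}$.
Consequently its fibre over $(\mathrm{id},0)$, which is finite and nonempty, consists
of isolated points of $B\cap f^{-1}(\phi(0))$.

If the sets $Z$ of two good islands met, they would share a component. That component
has a point over $(g,0)$, which would lie on both islands.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $q\ge1$ and that each $\theta(W_i)$ is finite. Let $X_u$ be the
fibre of the moving curve over $u\in U$, and let $\phi_u:X_u\to\G$ be its map. These
maps are nonconstant: if $d=0$, all of $\cX$ would be mapped to $W_1$.

After shrinking $U$, we identify disjoint neighbourhoods of the $q$ sections with
products of $U$ and a disc, in such a way that the sections become $\{\zeta=0\}$. In
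the $i$-th neighbourhood, write the map to $\G$ as $\phi_i(u,\zeta)$, so that
$\phi_i(u,0)=W_i$. Each $\phi_i$ has rank $N$ outside a proper analytic set, and for
general $u_0$ this set meets $X_{u_0}$ in finitely many points. Rescaling $\zeta$ and
shrinking $U$ about $u_0$, we may assume that the discs have radius $3$ and that each
$\phi_i$ is a submersion near $\overline U\times\{|\zeta|=1\}$.

We now adjoin to $u$ one more parameter $u'$, close to $1$, and replace
$\phi_i(u,\zeta)$ by $\phi_i(u,u'\zeta)$. Then $u\mapsto\phi_i(u,\zeta)$ is itself a
submersion for each $|\zeta|=1$. Hence $u\mapsto g^{-1}\phi_i(u,\zeta)$ carries the
normalized Lebesgue measure of $U$ to a measure at most $c\,dW$. This holds uniformly
for $|\zeta|=1$ and for $g$ near the identity.

Fix a large integer $p$. The constants $c$ below do not depend on it. Take $\rho=c/p$
and a neighbourhood $V$ of the identity so small that the hypothesis of
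Lemma~\ref{hartogs} holds for all $i$, all $u\in U$ and all $g\in V$. Put
$$G_k(u,g)=\sum_{i=1}^q\sum_{j=1}^p
\big\langle b\big(g^{-1}\phi_i(u,\zeta_j),\rho\big)\big\rangle\;.$$
By Proposition~\ref{branches}, the upper limit of the mean of $G_k$ over $U\times V$
is at most a constant times $p\rho^2$, hence at most $c/p$. By Fatou's lemma, there
are a point $u\in U$ and a subsequence along which the mean of $G_k(u,\cdot)$ over $V$
is at most $2c/p$.

Apply Proposition~\ref{islands} and Lemma~\ref{hartogs} to the curve $\phi_u$ and to
its $q$ unit discs. For almost all $g\in V$,
$$\sum_{i=1}^q\langle\nu(W_i)\rangle\ge q-\Lambda d-G_k(u,g)-o(1)\;.$$
The left side does not depend on $g$. We take the mean over $V$, let $k\to\infty$ along
the subsequence, and use (\ref{defect}). This gives
$$\sum_{i=1}^q\big(1-\theta(W_i)\big)\ge q-\Lambda d-\frac{2c}p\;.$$
Letting $p\to\infty$ proves the theorem.
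\end{proof}

\begin{proof}[Proof of Corollary~\ref{alg}]
(i) If $N=1$, use the curve $\G=\PP^1$ itself. Otherwise the equations of the
hypersurfaces define a rational map from $\G$ to $\PP^{N-1}$. Resolve it by a
modification which, near each $W_i$, is the blow-up of that point. The exceptional
divisors over the $W_i$ are disjoint sections of the resolved map. Over a small ball
of regular values, each connected component of the pre-image is a moving curve, and
each section lies in one of them. By B\'ezout's theorem, the degrees of these moving
curves add up to at most $p^{N-1}\deg\G$. Apply Theorem~\ref{main} to each of them and
add.

(ii) Suppose that no nonzero section of $\cO_\G(p)$ vanishes on $\cE_\epsilon$, and let
$q=\dim H^0(\G,\cO_\G(p))$. Then there are $W_1,\dots,W_q\in\cE_\epsilon$ and sections
$s_1,\dots,s_q$ such that $s_i(W_j)\ne0$ exactly when $i=j$. Consider the sums
$\sum l_is_i$, where $l_i$ is a linear form vanishing at $W_i$. They have degree $p+1$,
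they vanish at all the $W_j$, and their differential at any given $W_j$ is arbitrary.
So $N$ general such sums meet transversally at every $W_j$, and (i) gives
$$\epsilon q\le\Lambda\,(p+1)^{N-1}\deg\G\;.$$
Since $q\ge(p+1)^N/C$, this forces $p+1\le C\Lambda/\epsilon$. If $\ell=m$, then
$\G=\PP^m$ and $q\ge(p+1)^m/m!$, so that $p+1\le m!\,\Lambda/\epsilon$.
\end{proof}

\section{Entire mappings of maximal growth}\label{s-entire}

It remains to prove Theorem~\ref{picard}. We use the following well-known estimate
(cf.\ \cite{Ca}).

\begin{lemma}\label{bezout}
Let $F:\C^n\to\C^m$ be entire and nonconstant, and let $j\ge1$ and $\alpha>1$. Then
$t_j(r)+T_j(r)=O\big((\log\|F\|_{\alpha r})^j\big)$.
\end{lemma}

\begin{proof}
We have $F^*\omega=\ddc u$, where $u=\log(1+|F|^2)\ge0$. Put
$\Theta=F^*\omega^{j-1}\wedge(\ddc\log|z|^2)^{n-j}$. The measure
$\sigma_r=d^c\log|z|^2\wedge\Theta$ on $\partial B_r$ is positive and has mass
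$t_{j-1}(r)$. By the Lelong--Jensen formula,
$$2T_j(r)=\int u\,d\sigma_r-\int u\,d\sigma_1-
\int_{1<|z|<r}u\,\Theta\wedge\ddc\log|z|^2\le t_{j-1}(r)\max_{|z|\le r}u\;.$$
Since $t_j$ is increasing, $t_j(r)\le T_j(\alpha'r)/\log\alpha'$ for every $\alpha'>1$.
The lemma follows by induction, starting from $t_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{picard}]
For $\ell=1$, condition (a) holds because $F$ is transcendental. Let $\ell\ge2$. Choose
$r_k\to\infty$ such that $T_\ell(r_k)\ge m_k^\ell/c$, where $m_k=\log\|F\|_{2r_k}$.
Since $F$ is transcendental, $\log r_k=o(m_k)$. Take $h_k=1/2$, so that $R_k<1.7\,r_k$.
Cauchy's estimates give $\lambda=O(m_k)$ on $B_{R_k}$. By (\ref{xj}) and
Lemma~\ref{bezout},
$$A(R_k)=O(m_k^{\ell-1}),\quad S(R_k)=O(m_k^\ell),\quad
S'(R_k)=O(m_k^{\ell-1}+m_k\log r_k)\;.$$
Hence (b) holds for some $\kappa$. If $\ell=m=n$, the omitted points belong to $\cE_1$,
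which lies on an algebraic hypersurface by Corollary~\ref{alg}.
\end{proof}

\end{document}
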